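\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mfH}{\mathfrak{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PGSp}{\operatorname{PGSp}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

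\begin{document}

\title[Abelianization and finiteness]{Abelianization and finiteness in the Galois
cohomology of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Geometric Finiteness Conjecture on forms with good reduction and
the geometric case of the Properness Conjecture on the global-to-local map. For
every almost simple complex group $G$ we determine the least dimension of a
complex variety over whose function field these finiteness properties fail for
$G$-torsors. It is $3$, $4$ or $\infty$, and it is also the least dimension in
which the abelianization map, with values in the cohomology of the
crossed-module $[G^{\mathrm{sc}}\to G]$, fails to be injective. The proof uses
triple Massey products to turn cycles on a product of three elliptic curves
into torsors that are everywhere locally isomorphic.
\end{abstract}

\maketitle

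\tableofcontents

\section{Introduction}

Cohomology with coefficients in a crossed-module, as presented by Noohi
\cite{Noohi}, owes much of its interest to Borovoi's work on reductive groups
\cite{Bor}. To a connected reductive group $G$ over a field $K$ one attaches the
braided crossed-module $[\Gsc\to G]$. Its first Galois cohomology is an abelian
group $H^1_{\ab}(K,G)$, and there is an abelianization map
  $$\ab\colon H^1(K,G)\to H^1_{\ab}(K,G).$$
Over number fields, and over function fields of complex surfaces \cite{CGP},
this map reduces the local-global theory of $G$-torsors to abelian cohomology,
and finiteness theorems follow. In higher dimension $\ab$ is not injective.
The question we address is whether the finiteness theorems survive anyway.

They have been conjectured to survive. Let $k$ be a field of characteristic
zero and of type (F) in the sense of Serre, for instance $\bbC$. Let $K$ be the
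function field of a normal geometrically integral $k$-variety $X$, and $V_X$
the set of valuations of $K$ given by the prime divisors of $X$. The
{\em Geometric Finiteness Conjecture} says that a reductive $K$-group has only
finitely many forms with good reduction at all $v\in V_X$. The
{\em Properness Conjecture} says that
  $$\lambda_X\colon H^1(K,G)\to\prod_{v\in V_X}H^1(K_v,G)$$
has finite fibers for every reductive $K$-group $G$. We quote both from
\cite[\S1]{Rap}; see \cite{RR} for the background. The first is known for inner
forms of type $A$, and for several other families over curves \cite{CRR} and
over $p$-adic surfaces \cite{Rap}. The second is known for tori.

We show that both conjectures are false. For almost simple groups we also show
that finiteness holds only when abelianization forces it. Given an almost
simple group $G$ over $\bbC$, set
 $$d(G):=\begin{cases}
   \infty & \text{if $G=\Sp_{2n}$, or $G=\SL_n/\mu_m$ with $\gcd(m,n/m)=1$,}\\
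   4 & \text{if $G=\PGSp_{2n}$ with $n\geq 3$ odd,}\\
   3 & \text{otherwise.}
 \end{cases}$$

\begin{thm}\label{T:main}
Let $G$ be an almost simple algebraic group over $\bbC$.
\begin{enumerate}
\item Let $X$ be a smooth complex variety with $\dim X<d(G)$, and $K=\bbC(X)$.
Then $\ab$ is injective on $H^1(K,G)$, only finitely many classes in $H^1(K,G)$
are unramified on $X$, and $\lambda_X$ has finite fibers.
\item Suppose $d(G)<\infty$. There are a complex abelian variety $X$ of
dimension $d(G)$, a $G$-torsor $\xi_0$ on $X$, and infinitely many classes in
$H^1(K,G)$, $K=\bbC(X)$, which have the same image as $\xi_0$ under $\ab$ and are
isomorphic to $\xi_0$ over $K_v$ for every discrete valuation $v$ of $K$. If
$G$ is not of type $A$ or $C$, one can take $\xi_0$ trivial.
\end{enumerate}
\end{thm}

The construction also produces counterexamples in almost every Dynkin type.

\begin{thm}\label{T:types}
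Let $\Phi$ be an irreducible root system.
\begin{enumerate}
\item There is a simply connected group $H$ of type $\Phi$ over the function
field $K$ of a complex abelian threefold such that
  $$\ker\Big(H^1(K,H)\to\prod_v H^1(K_v,H)\Big)$$
is infinite, where $v$ runs over all discrete valuations of $K$. If
$\Phi=A_{\ell-1}$ for a prime $\ell\equiv1\pmod 3$, then $\bbC$ can be replaced by
any algebraically closed field of characteristic zero.
\item If $\Phi\neq A_1$, there is a complex abelian variety of dimension at most
$4$ whose function field carries infinitely many non-isomorphic adjoint groups
of type $\Phi$ with good reduction at every discrete valuation.
\end{enumerate}
\end{thm}

The exception $A_1$ is necessary, by Theorem \ref{T:main}(1). The proofs have
three parts, which we now describe together with the earlier work they use.

\medskip
\noindent{\em The cycles.}
The source of infinitude is the group $\CH^2(X)/\ell$ of a threefold. Schoen
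\cite{Schoen}, building on Bloch and Esnault \cite{BE}, gave the first examples
in which it is infinite. Totaro \cite{Totaro} treated every prime $\ell$ on very
general abelian threefolds, and Diaz \cite{Diaz} did so on products of three very
general elliptic curves. It is well known that $H^3_{\nr}(X,\bbZ/\ell)$ is then
infinite too. We need a sharper statement: infinitely many cycles must survive
pullback by isogenies of degree $\ell$ in two of the three factors. This is
proved in $\S$\ref{S:cycles}. The method there is Nori's isogeny method
\cite{Nori} in the form given to it by Totaro and Diaz, and we start from a cycle
constructed by Diaz.

\medskip
\noindent{\em The Massey products.}
Every class in $H^3(K,\bbZ/2)$ of a complex threefold is a symbol, so for $G_2$
one could stop at Totaro's theorem. For groups such as $\operatorname{SO}_5$ or
$\SL_1(D)$ this is not enough. One needs infinitely many unramified classes of
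the form $[D]\cup(f)$ for a {\em single} division algebra $D$. The main new step,
in $\S$\ref{S:Massey}, provides them. We write the unramified class attached to
a cycle in terms of a triple Massey product. We then use the vanishing of such
products in Galois cohomology, due to Hopkins--Wickelgren, Matzri,
Efrat--Matzri and Min\'a\v c--T\^an \cite{HW,EM,MT}.

\medskip
\noindent{\em The torsors.}
The positive half of Theorem \ref{T:main} is proved in $\S$\ref{S:abelian}. It
is a consequence of known results, chiefly Serre's Conjecture II for surfaces.
In $\S$\ref{S:torsors} we turn the classes $[D]\cup(f)$ into torsors, one type at
a time. Appendix A collects the facts on unramified cohomology that we use.

\medskip
\noindent{\em What remains open.}
Our examples have dimension at least three over an algebraically closed field.
They say nothing about the arithmetic versions of the two conjectures, which
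concern finitely generated fields, or about curves and surfaces over other
fields of type (F). We also do not classify the semisimple groups that have
several simple factors, all of type $A$ or $C$.

\section{Notation and conventions}

Throughout, $k$ is an algebraically closed field of characteristic zero and
$\ell$ is a prime. We fix a compatible system of roots of unity in $k$ and drop
Tate twists. Cohomology is \'etale or Galois cohomology, and $H^i(-)$ without
coefficients means $H^i(-,\bbZ/\ell)$. The Kummer class of $f\in K^*$ is $(f)$.
Varieties are irreducible.

Every discrete valuation $v$ of a function field $K$ over $k$ is trivial on $k$.
We write $K_v$ for the completion and $\mathcal O_v$ for its ring of integers. A
class in $H^1(K,G)$ is {\em unramified on $X$} if, for all $v\in V_X$, its image
in $H^1(K_v,G)$ comes from $H^1(\mathcal O_v,G)$. A $K$-group has {\em good
reduction} at $v$ if over $K_v$ it extends to a reductive
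$\mathcal O_v$-group scheme.

We count $B_2$ as type $C$ and $D_3$ as type $A$. The Pfister form
$\langle1,a_1\rangle\otimes\cdots\otimes\langle1,a_n\rangle$ is written
$\pf{a_1,\dots,a_n}$. Since $-1$ is a square in all our fields, their Witt rings
are killed by $2$.

The field $\bbC$ is used only as an abstract field. We identify it freely with
the algebraic closure of any of its finitely generated extensions. This does
not affect split groups, which are defined over $\bbQ$.

\section{The abelian part of $H^1$}\label{S:abelian}

Let $G$ be a semisimple group over $\bbC$, and $\mu$ the kernel of $\Gsc\to G$. The
inclusion $[\mu\to1]\to[\Gsc\to G]$ is an equivalence of crossed-modules, so it
induces an isomorphism on cohomology (\cite{Bor}; \cite[\S5.4]{Noohi}). Thus
$H^1_{\ab}(K,G)=H^2(K,\mu)$, and $\ab$ is the usual connecting map. By twisting
\cite[I.5.7]{Serre}, the fiber of $\ab$ through a class $\xi$ is the orbit set
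\begin{equation}\label{E:fiber}
   H^1(K,{}_\xi\Gsc)/H^1(K,\mu).
\end{equation}

\begin{lem}\label{L:finite}
Let $X$ be a smooth complex variety, $K=\bbC(X)$, and suppose that $\ab$ is
injective on $H^1(K,G)$. Then only finitely many classes are unramified on $X$,
and $\lambda_X$ has finite fibers.
\end{lem}

\begin{proof}
Classes unramified on $X$ map into $H^2_{\nr}(X,\mu)$, which is finite by (A1).
Any class $\xi$ is unramified on some dense open $U\subset X$. So is every class
in the fiber of $\lambda_X$ through $\xi$, and we apply the first assertion to $U$.
\end{proof}

To prove Theorem \ref{T:main}(1) it remains to check that $\ab$ is injective
when $\dim X<d(G)$.

\subsection{The case of dimension at most two}

Here $H^1(K,H)$ is trivial for every simply connected semisimple $K$-group $H$.
This is Serre's Conjecture II for these fields; see \cite{CGP} and
\cite{dJHS}. So \eqref{E:fiber} is a point.

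\subsection{The case of type $A$}\label{SS:A}

Let $G=\SL_n/\mu_m$. Then ${}_\xi\Gsc=\SL_1(A)$ for a central simple algebra $A$ of
degree $n$ and of exponent dividing $m$. We have
$H^1(K,\SL_1(A))=K^*/\Nrd(A^*)$, and $f\in K^*/K^{*m}=H^1(K,\mu_m)$ acts as
multiplication by $f^{n/m}$. So \eqref{E:fiber} is
\begin{equation}\label{E:fiberA}
   K^*/\Nrd(A^*)K^{*\,n/m}.
\end{equation}
The group $K^*/\Nrd(A^*)$ is killed by the index of $A$, whose prime factors
divide $m$. Hence \eqref{E:fiberA} is trivial if $\gcd(m,n/m)=1$.

\subsection{The case of type $C$}\label{SS:C}

For $G=\Sp_{2n}$ there are no nontrivial torsors. For $G=\PGSp_{2n}$, torsors
are algebras of degree $2n$ with symplectic involution, and $\ab$ takes the
Brauer class. If $D$ is a quaternion division algebra, the fiber over $[D]$ is
the set of similarity classes of hermitian forms of rank $n$ over $D$
\cite[\S\S4, 29]{KMRT}. Such a form $h$ has a diagonalization with entries in
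$K^*$. By Jacobson's theorem \cite[Ch.~10, \S1]{Scharlau} it is determined up to
isometry by its trace form $n_D\otimes h$, where $n_D$ is the norm form of $D$.

Suppose that $n$ is odd and $\dim X\leq3$. The algebra has index at most $2$,
and the fiber over the split algebra is a point. Otherwise, scale $h$ so that
its determinant is $1$. Then $n_D\otimes(h\perp\langle1\rangle)$ lies in $I^4K$,
which is zero because $K$ is a $C_3$ field. So the trace form of $h$ has Witt
class $n_D$, and $h\cong\langle1,\dots,1\rangle$. This completes the proof of
Theorem \ref{T:main}(1).

\section{Cycles on a product of three elliptic curves}\label{S:cycles}

By an {\em elementary isogeny} we mean a map
  $$\psi=1\times\psi_2\times\psi_3\colon E_1\times E_2\times E_3\to
        E_1\times E_2'\times E_3',$$
where $\psi_2$ and $\psi_3$ are isogenies of elliptic curves of degree $\ell$. The
goal of this section is the following.

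\begin{prop}\label{P:cycles}
For every prime $\ell$ there is an elementary isogeny $\psi\colon X\to X'$ over
$\bbC$ such that $\psi^*\colon\CH^2(X')/\ell\to\CH^2(X)/\ell$ has infinite image.
If $\ell\equiv1\pmod3$, there is one over every $k$.
\end{prop}

\subsection{Classes that survive at the generic point}

The next lemma is a form of an argument of Gabber \cite{Gabber}.

\begin{lem}\label{L:Gabber}
Let $k'$ be an algebraic closure of $k(j)$, and $E$ the elliptic curve over $k'$
with invariant $j$. There is a class $e\in H^1(E)$ such that, for every
$k$-variety $Y$, the map
  $$H^i(k(Y))\to H^{i+1}(k'(Y\times E)),\qquad \eta\mapsto\eta\cup e,$$
is injective.
\end{lem}

\begin{proof}
Embed $k'$ in $\bigcup_nk((q^{1/n}))$ so that $E$ becomes the Tate curve
$\mathbb G_m/q^{\bbZ}$. Let $e$ be the class of the isogeny
$\mathbb G_m/q^{\bbZ/\ell}\to\mathbb G_m/q^{\bbZ}$, $u\mapsto u^\ell$. Put
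$F_0=k(Y)((u))$ and $F=\bigcup_nF_0((q^{1/n}))$. The unit $u$ defines an $F$-point
of $E$. Its $x$-coordinate reduces to $u/(1-u)^2$, which is transcendental over
$k(Y)$. We get an embedding $k'(Y\times E)\subset F$ under which $e$ becomes a
nonzero multiple of $(u)$. The fields $F$ and $F_0$ have the same absolute Galois
group, and the residue of $\eta\cup(u)\in H^{i+1}(F_0)$ is $\pm\eta$.
\end{proof}

\subsection{The very general case}

Fix $m\geq3$ prime to $\ell$. Let $\mfH$ be the upper half plane. For $n$ divisible
by $m$, put $S_n=(\Gamma(n)\backslash\mfH)^3$ and $F_n=\bbC(S_n)$. Let
$F_\infty=\bigcup F_n$, let $\Omega$ be an algebraic closure of it, and put
$\mcN=\Gal(\Omega/F_\infty)$. The three universal elliptic curves give an abelian
threefold $X=E_1\times E_2\times E_3$ over $F_m$. All its torsion points are
defined over $F_\infty$. Set
  $$V=H^1(E_{1,\Omega},\bbZ_\ell)\otimes H^1(E_{2,\Omega},\bbZ_\ell)\otimes
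      H^1(E_{3,\Omega},\bbZ_\ell),\qquad V_{\bbQ}=V\otimes\bbQ.$$
This is a K\"unneth summand of $H^3(X_\Omega,\bbZ_\ell)$. The other summands are
supported on divisors, so they vanish at the generic point. The group
$\Gal(\Omega/F_m)$ acts on $V$ through $\SL_2(\bbZ_\ell)^3$, onto which it maps,
and $\mcN$ acts trivially.

\begin{lem}\label{L:inject}
The map $V/\ell^N\to H^3(\Omega(X),\bbZ/\ell^N)$ is injective for all $N$. The
same holds after replacing the $E_i$ by isogenous curves.
\end{lem}

\begin{proof}
For $N=1$ the map is nonzero, by three applications of Lemma \ref{L:Gabber}. Its
kernel is a submodule of the irreducible $\SL_2(\mathbb F_\ell)^3$-module $V/\ell$,
so it is zero. For general $N$, (A4) now shows that the map is injective on
$\ell$-torsion. The $j$-invariants of any isogenous triple are again a
transcendence basis of $\Omega$ over $\bbC$. So that triple is conjugate to
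$(E_1,E_2,E_3)$ by an automorphism of $\Omega$.
\end{proof}

\begin{lem}\label{L:H1}
If $\Pi$ has finite index in $\SL_2(\bbZ)^3$, then $H^1(\Pi,V_\bbQ)=0$. The same
holds for the continuous cohomology of an open subgroup of
$\SL_2(\hat\bbZ)^3$.
\end{lem}

\begin{proof}
After passing to a subgroup of finite index, $\Pi=\Pi_1\times\Pi_2\times\Pi_3$.
Write $V_\bbQ=V_1\otimes V_2\otimes V_3$. As $V_i^{\Pi_i}=0$,
inflation-restriction embeds $H^1(\Pi,V_\bbQ)$ in
$H^1(\Pi_1,V_1)\otimes(V_2\otimes V_3)^{\Pi_2\times\Pi_3}=0$.
\end{proof}

Let $L\subset\Omega$ be finite over $F_m$, and let $z$ be a codimension two cycle on
$X_L$ that is homologically trivial on $X_\Omega$. Choose a closed subset $Z$ of
codimension two, defined over $L$ and containing the support of $z$. Choose also
$\tilde\eta\in H^3(X_\Omega\smallsetminus Z_\Omega,\bbZ_\ell)$ with boundary $z$. Then
$\sigma\mapsto(\sigma-1)\tilde\eta$ is a cocycle of $\Gal(\Omega/L)$ with values in
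$H^3(X_\Omega,\bbZ_\ell)$, and it represents the $\ell$-adic Abel--Jacobi class of
$z$. We write $\alpha(z)\in H^1(L,V_\bbQ)$ for the class of its $V$-component.

The result that we take from Diaz is this: {\em there are $L$ and $z$ with
$\alpha(z)\neq0$.} In his terminology, $z$ is a primitive cycle; see
\cite[\S3 and the proof of Theorem 1.1]{Diaz}. Enlarging $L$ keeps $\alpha(z)$
nonzero, so we take $L$ Galois over $F_m$ and $Z$ defined over $F_m$. The first
half of the next proof follows \cite[\S4]{Diaz}.

\begin{lem}\label{L:inertia}
There are
\begin{itemize}
\item a valuation $w$ of $\Omega$ whose restriction to $F_\infty$ is the order of
vanishing along an irreducible analytic hypersurface $\Delta\subset\mfH^3$,
\item an element $\iota\in\mcN$ of the inertia group of $w$, and
\item an integer $c\geq0$,
\end{itemize}
with the following property. For each $N$ there is
$\eta\in H^3_{\nr}(X_\Omega,\bbZ/\ell^N)$ such that the set of classes
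$(\sigma-1)(\iota-1)\eta$, $\sigma\in\mcN$, contains the image of $\ell^cV$.
\end{lem}

\begin{proof}
The inertia groups of the prime divisors of $S_m$ generate a subgroup
$\Gal(L/L_0)$ of $\Gal(L/F_m)$. By purity, $L_0$ is the function field of a finite
\'etale cover $S$ of $S_m$. Suppose that $\Gal(L/L_0)$ fixes $\alpha(z)$. Then the
pushforward $z_0$ of $z$ to $X_{L_0}$ has $\alpha(z_0)\neq0$. The closure of $z_0$
in the abelian scheme over $S$ is homologically trivial on the fibers. So
$\alpha(z_0)$ comes from $H^1(S,V_\bbQ)$, which is zero by Lemma \ref{L:H1}. This
is a contradiction.

Hence there are a valuation $w$ of $\Omega$ above a prime divisor of $S_m$, and an
element $\iota$ of its inertia group, such that $\alpha(\iota z-z)\neq0$. We have
$\iota\in\mcN$ because each $S_n\to S_m$ is \'etale. All valuations above the given
divisor are conjugate. After replacing $(w,\iota,z)$ by a conjugate triple, $w$
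has the required form.

The boundary of $(\iota-1)\tilde\eta$ is $\iota z-z$. Put
$\mcN_L=\mcN\cap\Gal(\Omega/L)$. For $\sigma\in\mcN_L$, let $\beta(\sigma)$ be the
$V$-component of $(\sigma-1)(\iota-1)\tilde\eta$. Then
$\beta\colon\mcN_L\to V$ is a continuous homomorphism, and it is the restriction
of $\alpha(\iota z-z)$. It is nonzero, by Lemma \ref{L:H1} applied to
$\Gal(LF_\infty/L)$. Its image is a $\bbZ_\ell$-submodule that is stable under an open
subgroup of $\SL_2(\bbZ_\ell)^3$. Such a subgroup acts irreducibly on $V_\bbQ$, so
the image contains $\ell^cV$ for some $c$. We take for $\eta$ the reduction of
$\tilde\eta$ modulo $\ell^N$, restricted to the generic point.
\end{proof}

Put $N=c+1$. Choose cyclic isogenies $\varphi_i\colon E_i^\varphi\to E_i$ of degree
$\ell^N$ for $i=2,3$, and let
$\varphi=1\times\varphi_2\times\varphi_3\colon X^\varphi\to X$. This map is defined
over $F_\infty$.

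\begin{lem}\label{L:Hecke}
The group $\varphi^*H^3_{\nr}(X_\Omega,\bbZ/\ell^N)$ is infinite.
\end{lem}

\begin{proof}
Suppose that it is finite. Each class has an open stabilizer, so there is a
finite Galois extension $L'/F_m$ such that $\mcN'=\mcN\cap\Gal(\Omega/L')$ fixes
the group pointwise. Let $B\subset\mfH^3$ be the preimage of the branch divisor of
$L'$ in $S_m$. Since $\SL_2(\bbZ_{(\ell)})$ is dense in $\SL_2(\mathbb R)$, there is
$g\in\SL_2(\bbZ_{(\ell)})^3$ with $g\Delta\not\subset B$.

The rule $f\mapsto f\circ g^{-1}$ is an automorphism of $F_\infty$. Extend it to an
automorphism $\tilde g$ of $\Omega$, and write
$\sigma_g=\tilde g\sigma\tilde g^{-1}\in\mcN$ for $\sigma\in\mcN$. The element
$\iota_g$ lies in the inertia group of a valuation above $g\Delta$. As $L'$ is
unramified there, $\iota_g\in\mcN'$.

Let $X^g$ be the conjugate of $X_{F_\infty}$ by $\tilde g$. There is a product of
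three isogenies $\rho\colon X\to X^g$ of degree prime to $\ell$. It is defined
over $F_\infty$, because the torsion points of both sides are. The map
$\rho^*\tilde g$ is an automorphism of $V$. With $\eta$ as in Lemma
\ref{L:inertia}, put $\eta_g=\rho^*\tilde g\,\eta$. This class is unramified on
$X_\Omega$, and
  $$(\sigma_g-1)(\iota_g-1)\eta_g=\rho^*\tilde g\,(\sigma-1)(\iota-1)\eta
       \qquad(\sigma\in\mcN).$$
So the left sides cover the image of $\ell^cV$. They are all killed by
$\varphi^*$, since $\varphi^*$ commutes with $\mcN$ and $\iota_g$ fixes
$\varphi^*\eta_g$.

By Lemma \ref{L:inject} for $X^\varphi$, the restriction of $\varphi^*$ to
$\ell^cV$ is therefore divisible by $\ell^{c+1}$. This is false: $\varphi_2$ and
$\varphi_3$ are cyclic, so $\varphi^*$ is nonzero on $V/\ell$.
\end{proof}

We can now prove the first assertion of Proposition \ref{P:cycles}. By Lemma
\ref{L:Hecke} and (A1), the image of $\varphi^*\CH^2(X_\Omega)$ in
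$\CH^2(X^\varphi_\Omega)/\ell^N$ is infinite. Write $\varphi$ as a composite of $N$
elementary isogenies $\psi$. Suppose that each $\psi^*$ has finite image modulo
$\ell$, that is, has image in the sum of $\ell\CH^2$ and a finitely generated
group. By induction, $\varphi^*$ has image in the sum of $\ell^N\CH^2$ and a finitely
generated group, a contradiction. So one of the $\psi$ has the required property
over $\Omega\cong\bbC$.

\subsection{In the presence of complex multiplication}

Let $\ell\equiv1\pmod3$, and let $E$ be the Fermat cubic over $k$. Schoen's theorem
\cite{Schoen}, together with rigidity \cite{Lecomte}, says that
$\CH^2(E^3)/\ell$ is infinite. Write $\ell=\pi\bar\pi$ in $\operatorname{End}(E)$.
The integer $t=\pi+\bar\pi$ is prime to $\ell$.

In $\Pic(E\times E)$, the sum of the graphs of $\pi$ and $\bar\pi$ differs from $t$
times the diagonal by a combination of fibers of the two projections. Such a
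fiber, acting on one factor of $E^3$, gives an endomorphism of $\CH^2(E^3)/\ell$
that factors through the finite group $\CH^*(E^2)/\ell$. So the sum of the four
maps $(1\times\psi_2\times\psi_3)^*$, with $\psi_2,\psi_3\in\{\pi,\bar\pi\}$, differs
from multiplication by $t^2$ by a map with finite image. One of the four must
have infinite image. This completes the proof of Proposition \ref{P:cycles}.

\section{Unramified classes via Massey products}\label{S:Massey}

We use the following theorem \cite{EM,MT}. {\em Let $K$ be a field containing a
primitive $\ell$-th root of unity, and let $a,p,q\in H^1(K)$ satisfy
$a\cup p=p\cup q=0$. Then the Massey product $\langle a,p,q\rangle$ contains
zero.} Since this product is a coset of $a\cup H^1(K)+H^1(K)\cup q$, all its
elements lie in that subgroup.

Let $C$ be a smooth affine curve over $k$, and let $\psi_i\colon E_i\to E_i'$,
$i=2,3$, be isogenies of degree $\ell$. Put
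  $$Y=C\times E_2\times E_3,\quad Y'=C\times E_2'\times E_3',\quad
    \psi=1\times\psi_2\times\psi_3\colon Y\to Y'.$$
The groups $\psi_2^*H^1(E_2')$ and $\psi_3^*H^1(E_3')$ have order $\ell$. Let $a$ and
$b$ be generators of them. Recall from (A1) the map
$\partial\colon H^3_{\nr}(Y)\to\CH^2(Y)/\ell$.

\begin{prop}\label{P:Massey}
For every $z\in\CH^2(Y')/\ell$ there is $f\in k(Y)^*$ such that $a\cup b\cup(f)$ is
unramified on $Y$ and
  $$\partial\big(a\cup b\cup(f)\big)=\psi^*z.$$
\end{prop}

\begin{proof}
The classes $z$ for which this holds form a group, so we may take $z$ to be the
class of an irreducible curve $W$. If $W$ lies over a point of $C$, then $z=0$,
because $\Pic(C)$ is divisible. Otherwise the normalization $C_1$ of $W$ is finite
over $C$. Then $z$ is the pushforward of the graph of a map
$(P,Q)\colon C_1\to E_2'\times E_3'$. Pushforward along $C_1\to C$ commutes with
$\psi^*$ and $\partial$, and sends $a\cup b\cup(f)$ to $a\cup b\cup(Nf)$, where $N$ is
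the norm. So we may assume that $C_1=C$ and that $W$ is the graph.

Now $Z=\psi^{-1}(W)$ is the transversal intersection of the smooth divisors
  $$D_P=\{(t,t_2,t_3):\psi_2(t_2)=P(t)\},\qquad
    D_Q=\{(t,t_2,t_3):\psi_3(t_3)=Q(t)\}.$$
Since $C$ is affine, $H^2(C)=0$, and
  $$H^2(C\times E_2')=\big(H^1(C)\otimes H^1(E_2')\big)\oplus H^2(E_2').$$
The map $\psi_2^*$ kills the last summand. So the class of $D_P$ in $H^2(Y)$ is
$a\cup p$ for some $p\in H^1(C)$. In the same way, the class of $D_Q$ is $q\cup b$
for some $q\in H^1(C)$. Finally, $p\cup q\in H^2(C)=0$.

We compute in the Godement resolution $\mcA$ of $\bbZ/\ell$ on the \'etale site of
$Y$. It is a sheaf of differential graded algebras, and its sections with
supports compute cohomology with supports. Represent $a,b,p,q$ by cocycles
denoted by the same letters. Let $u$ and $v$ be cocycles supported on $D_P$ and
$D_Q$ that represent their cycle classes with supports. Then $uv$ represents the
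class of $Z$ in $H^4_Z(Y)$. Choose cochains $x,y,s$ of degree one on $Y$ with
  $$dx=ap-u,\qquad dy=pq,\qquad ds=qb-v,$$
and put $\gamma=-(ayb+aps+xv)$. We find
  $$d\gamma=apqb-(apqb-apv)-(apv-uv)=uv.$$
So $\gamma$ is a cocycle on $Y\smallsetminus Z$ with boundary $Z$. By (A1), it
defines a class $\eta\in H^3_{\nr}(Y)$ with $\partial\eta=\psi^*z$.

Restrict to the generic point, and put $K=k(Y)$. There $u=v=0$, so
$aps=d(xs)+xqb$. Therefore
  $$\eta=-[ay+xq]\cup b\qquad\text{in }H^3(K).$$
As $dx=ap$ and $dy=pq$ over $K$, the class $[ay+xq]$ belongs, up to sign, to
$\langle a,p,q\rangle$. This Massey product agrees with the one in Galois
cohomology. Indeed, $\mcA(K)$ and the algebra of continuous cochains of the
Galois group with values in $\bbZ/\ell$ both map quasi-isomorphically to the algebra
of continuous cochains with values in the geometric stalk of $\mcA$.

By the theorem quoted above, $[ay+xq]=a\cup(f)+(f')\cup q$ for some
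$f,f'\in K^*$. Since $q\cup b=0$ in $H^2(K)$, we obtain
$\eta=-a\cup(f)\cup b=a\cup b\cup(f)$.
\end{proof}

\begin{thm}\label{T:symbols}
For every prime $\ell$ there are a complex abelian threefold $X$, classes
$a,b\in H^1(X)$, and functions $f_1,f_2,\ldots$ in $K=\bbC(X)$ such that the classes
  $$\eta_i=a\cup b\cup(f_i)\in H^3(K)$$
are nonzero, pairwise distinct, and unramified on $X$. If $\ell\equiv1\pmod3$, the
same holds over every $k$.
\end{thm}

\begin{proof}
Take $\psi\colon X\to X'$ as in Proposition \ref{P:cycles}, and let
$C=E_1\smallsetminus\{0\}$. The kernel of $\CH^2(X)/\ell\to\CH^2(Y)/\ell$ is a
quotient of the finite group $\Pic(E_2\times E_3)/\ell$. So $\psi^*\CH^2(Y')$ has
infinite image in $\CH^2(Y)/\ell$. By Proposition \ref{P:Massey}, the group
$H^3_{\nr}(Y)\cap\big(a\cup b\cup H^1(K)\big)$ is infinite. By (A3),
$H^3_{\nr}(X)$ has finite index in $H^3_{\nr}(Y)$.
\end{proof}

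Let $D$ be the cyclic $K$-algebra of degree $\ell$ with class $a\cup b$. It is a
division algebra, since $\eta_1\neq0$. By (A2), each $\eta_i$ vanishes over every
completion $K_v$. Together with (A4) this gives the following.

\begin{cor}\label{C:Nrd}
The $f_i$ are pairwise distinct in $K^*/\Nrd(D^*)$. Each of them is a reduced norm
from $D\otimes K_v$ for every discrete valuation $v$ of $K$.
\end{cor}

\section{Locally isomorphic torsors}\label{S:torsors}

We keep the notation $X$, $K$, $a$, $b$, $f_i$, $\eta_i$, $D$ of
$\S$\ref{S:Massey}. The pair $(a,b)$ defines a $(\bbZ/\ell)^2$-torsor on $X$. It
induces a $\PGL_\ell$-torsor on $X$ with generic fiber $D$. In this section
``locally'' means over $K_v$ for every discrete valuation $v$.

\subsection{The case of type $A$}

Let $G=\SL_n/\mu_m$ with $\gcd(m,n/m)>1$, and let $\ell$ be a prime factor of this
gcd. The diagonal embedding $\SL_\ell\to\SL_n$ induces a map $\PGL_\ell\to G$. This
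gives a $G$-torsor $\xi_0$ on $X$, whose algebra is $A=M_{n/\ell}(D)$.

Since $\ell$ divides $n/m$, we have $K^{*\,n/m}\subset\Nrd(D^*)=\Nrd(A^*)$. By
\eqref{E:fiberA}, the fiber of $\ab$ through $\xi_0$ is $K^*/\Nrd(D^*)$. By Corollary
\ref{C:Nrd}, the $f_i$ define distinct points of this fiber, all locally
isomorphic to $\xi_0$. This proves Theorem \ref{T:main}(2) in type $A$.

For any $n\geq2$ and any prime $\ell$ dividing $n$, the same corollary proves Theorem
\ref{T:types}(1) in type $A_{n-1}$, with $H=\SL_{n/\ell}(D)$. It also proves the
assertion there about other base fields.

\subsection{The case of type $C$}

From now on $\ell=2$. We regard $a$ and $b$ as square classes in $K$, so that
$n_D=\pf{a,b}$. We use the invariants $e_r\colon I^rK\to H^r(K)$. They are
unchanged by scaling, and a Pfister form with zero invariant is hyperbolic
\cite{OVV}. We also use the Arason--Pfister theorem that a form in $I^rK$ of
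dimension less than $2^r$ is hyperbolic \cite[Ch.~4, \S5]{Scharlau}.

Let $G=\PGSp_{2n}$, $n\geq2$. The map $\PGL_2\to G$ gives a $G$-torsor $\xi_0$ on
$X$. Over $K$ it corresponds to the hermitian form $h_0=\langle1,\dots,1\rangle$
over $D$; see $\S$\ref{SS:C}.

Put $h_i=\langle f_i,1,\dots,1\rangle$, of rank $n$. By Corollary \ref{C:Nrd},
$h_i$ is locally isometric to $h_0$. The trace forms of $h_i$ and $h_0$ differ in
the Witt ring by $\pf{a,b,f_i}$, so the $h_i$ are pairwise non-isometric. This
proves Theorem \ref{T:types}(1) in type $C_n$, with $H$ the isometry group of $h_0$.

\medskip
\noindent{\em When $n$ is even.}
The trace form of $h_i$ has Witt class $\pf{a,b,f_i}$, and its invariant $e_3$ is
$\eta_i$. So the $h_i$ are pairwise non-similar. This proves Theorem
\ref{T:main}(2) for $G$.

\medskip
\noindent{\em When $n$ is odd.}
Take $k'$, $E$ and $e$ as in Lemma \ref{L:Gabber}, with $k=\bbC$. Let $K'$ be the
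function field of the abelian fourfold $X_{k'}\times E$ over $k'\cong\bbC$, and write
$e=(t)$ with $t\in K'^*$. The classes $\eta_i\cup e\in H^4(K')$ are pairwise distinct
and unramified. By (A2), they vanish locally. So the forms
$\pi_i=\pf{a,b,f_i,t}$ are locally hyperbolic.

Consider the hermitian forms of rank $n$ over $D\otimes K'$ given by
  $$h_i'=\langle f_i,t,f_it,1,\dots,1\rangle.$$
The trace form of $h_i'$ has Witt class $\pi_i+n_D$, and that of $h_0$ has Witt
class $n_D$. So $h'_i$ is locally isometric to $h_0$.

Suppose that $h_i'\cong r\,h_j'$ with $r\in K'^*$. Then
$\pf{a,b,r}=\pi_i+r\pi_j$ in the Witt ring. The left side has dimension $8$ and the
right side lies in $I^4K'$, so both vanish. Applying $e_4$ gives $i=j$. This proves
Theorem \ref{T:main}(2) for $G$.

\subsection{The remaining types}

Let $G$ be almost simple, not of type $A$ or $C$. Then $\Gsc$ is
$\operatorname{Spin}_n$ with $n\geq7$, or is exceptional. It contains $G_2$ through
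the standard inclusions
  $$G_2\subset\operatorname{Spin}_7\subset\operatorname{Spin}_n,\qquad
    G_2\subset F_4\subset E_6\subset E_7\subset E_8,$$
all of which have Rost multiplier one \cite{GMS}.

The octonion algebra with norm form $\pf{a,b,f_i}$ is a $G_2$-torsor. It is locally
trivial, because $\eta_i$ vanishes locally. It induces a $\Gsc$-torsor
$\tilde\xi_i$ with Rost invariant $\eta_i$, and a $G$-torsor $\xi_i$ with
$\ab(\xi_i)=0$.

Suppose that $\xi_i\cong\xi_j$, and let $F$ be the function field of the quadric
$\pf{a,b,f_i}=0$. Over $F$ the torsor $\xi_i$ is trivial, so $\tilde\xi_j$ comes from
$H^1(F,\mu)$. As $\mu$ lies in a split torus of $\Gsc$, the torsor $\tilde\xi_j$ is
trivial over $F$. Thus $\eta_j$ vanishes over $F$. By Arason's theorem
\cite{Arason}, the kernel of $H^3(K)\to H^3(F)$ is $\{0,\eta_i\}$. Hence $i=j$.

This completes the proofs of Theorem \ref{T:main} and Theorem \ref{T:types}(1).

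\begin{rem}
Let $G$ be any connected reductive complex group with a simple factor that is not
of type $A$ or $C$. The torsors $\tilde\xi_i$ under that factor of $\Gsc$ stay
distinct in its adjoint group, which is a quotient of $G$. So they give
infinitely many locally trivial classes in $H^1(K,G)$.
\end{rem}

\subsection{Forms with good reduction}

We prove Theorem \ref{T:types}(2). If $\Phi$ is not of type $A$, apply Theorem
\ref{T:main}(2) to the adjoint group $G$ of type $\Phi$. The map
$H^1(K,G)\to H^1(K,\operatorname{Aut}G)$ has finite fibers, so we get infinitely
many forms of $G$. They are locally isomorphic to the twist of $G$ by $\xi_0$.
That twist is a reductive group scheme over a projective variety, so it has good
reduction at every discrete valuation.

Let $\Phi=A_{n-1}$ with $n\geq3$. Consider the hermitian forms of rank $n$
  $$h_i=\langle b,f_i,bf_i,1,\dots,1\rangle$$
for the extension $K(\sqrt a)/K$. Their trace forms $\pf a\otimes h_i$ have Witt
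classes $\pf{a,b,f_i}+n\pf a$. By Jacobson's theorem, each $h_i$ is locally
isometric to $\langle1,\dots,1\rangle$. Since $a$ defines an \'etale double cover
of $X$, the adjoint unitary group of $h_i$ has good reduction everywhere.

If the groups of $h_i$ and $h_j$ are isomorphic, then $h_i\cong r\,h_j$ for some
$r\in K^*$ \cite[\S\S26, 29]{KMRT}. Then
  $$n\pf{a,r}=\pf{a,b,f_i}+r\pf{a,b,f_j}$$
in the Witt ring. The left side is represented by a form of dimension at most $4$
and the right side lies in $I^3K$, so both vanish. Applying $e_3$ gives $i=j$.
This completes the proof of Theorem \ref{T:types}.

\section{Appendix A: review of unramified cohomology}

Let $Y$ be a smooth variety over $k$ with function field $K$, and let $R$ be a
finite abelian group. The groups $H^i(Y,R)$ are finite. We write
$H^i_{\nr}(Y,R)$ for the subgroup of $H^i(K,R)$ consisting of the classes with zero
residue along every prime divisor of $Y$. For (A1)--(A3) see \cite{BO} and
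\cite[\S\S3--4]{CT}.

\medskip
\noindent{\bf (A1)} The map $H^2(Y,R)\to H^2_{\nr}(Y,R)$ is surjective. For
$R=\bbZ/\ell^N$ there is an exact sequence
  $$H^3(Y,R)\longrightarrow H^3_{\nr}(Y,R)\stackrel{\partial}{\longrightarrow}
       \CH^2(Y)\otimes R.$$
In particular, $H^2_{\nr}(Y,R)$ and the kernel of $\partial$ are finite.

The map $\partial$ is computed as follows. Let $Z\subset Y$ be closed of codimension
two. By purity, $H^4_Z(Y,R)$ is the group of codimension two cycles supported on
$Z$ with coefficients in $R$. A class in $H^3(Y\smallsetminus Z,R)$ is unramified on
$Y$, and $\partial$ sends it to the class of its boundary in $H^4_Z(Y,R)$. The map
$\partial$ commutes with flat pullback and with finite flat pushforward.

\medskip
\noindent{\bf (A2)} If $Y$ is projective, a class in $H^i_{\nr}(Y,R)$ has zero
residue at every discrete valuation $v$ of $K$. Its image in $H^i(K_v,R)$ then comes
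from the residue field. That field has transcendence degree less than $\dim Y$
over $k$. So the image is zero if $i=\dim Y$.

\medskip
\noindent{\bf (A3)} If $Z\subset Y$ is a smooth prime divisor, the residue along $Z$
gives an exact sequence
  $$0\to H^3_{\nr}(Y,R)\to H^3_{\nr}(Y\smallsetminus Z,R)\to H^2_{\nr}(Z,R).$$

\medskip
\noindent{\bf (A4)} Let $F$ be any field containing $k$. We use two theorems of
Merkurjev and Suslin \cite{MS}. First, $H^2(F,\bbZ/\ell^N)$ is generated by symbols.
It therefore maps onto $H^2(F,\bbZ/\ell^{N-1})$, and so
$H^3(F,\bbZ/\ell)\to H^3(F,\bbZ/\ell^N)$ is injective. Second, if $D$ is a central
simple $F$-algebra of degree $\ell$ and $f\in F^*$, then $[D]\cup(f)=0$ in $H^3(F)$ if
and only if $f\in\Nrd(D^*)$ \cite[Theorem 12.2]{MS}.

\end{document}
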